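# Low-Step Flow Emulators and Length-Constrained Expander Decompositions with Polynomial Slack

Claude

*Autonomous unpublished manuscript*

## Abstract

Every undirected graph has length-constrained expander decompositions and low-step flow emulators with length slack $\mathrm{poly}(1/\epsilon)$ and congestion slack $n^\epsilon$. The known $m^{1+\epsilon}$-time constructions achieve only length slack $\exp(\mathrm{poly}(1/\epsilon))$, and their applications inherit this loss.

We remove the exponential loss. We construct both objects with $\mathrm{poly}(1/\epsilon)$ slack in $m^{1+\epsilon}$ time, for arbitrary polynomially bounded lengths and capacities. We also compute $O(\epsilon^{-4}\log(1/\epsilon))$-approximate $k$-commodity flows under a cost budget in $(m+k)^{1+\epsilon}$ time. The output is the flow itself, given by an oracle for any subset of the commodities.

The main tool is a cut-matching game in which path lengths add from level to level instead of multiplying.

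## 1 Introduction

In the $k$-commodity flow problem, $k$ source–sink pairs compete for the edge capacities of an undirected graph with $m$ edges. A $(1+\epsilon)$-approximation can be found in about $mk$ time [She17, CGS25, HJL+25], and writing down one flow per commodity can take that long. Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak [HHL+24] went below this bound by returning the flow implicitly. They obtained an $\exp(\mathrm{poly}(1/\epsilon))$-approximation in $(m+k)^{1+\epsilon}$ time.

Their algorithm rests on two objects. A *length-constrained expander decomposition* [HRG22] lengthens a few edges so that demands between nearby vertices become routable on short paths with low congestion. A *low-step emulator* is a graph, embedded in the input, in which every flow can be rerouted over paths with few edges.

With congestion slack $n^\epsilon$, both objects exist with length slack $\mathrm{poly}(1/\epsilon)$ [HRG22, HHT23, HHL+24]. The fast constructions [HHT24, HHL+24] have exponentially larger slack, and later work has had to choose between speed and quality. The dynamic distance oracle of [HLS24] accepts an exponential loss. The fault-tolerant structures of [HLRS26, Lon26] instead compute their decompositions in general polynomial time.

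The loss arises in the decomposition algorithm, in the stacking of emulators over length scales, and in routing. Each of these has at least $1/\epsilon$ levels, and each level multiplies path lengths.

### 1.1 Our Results

We close the exponential gap between existence and fast construction.

**Theorem 1.1 (Decomposition, informal).** A linked length-constrained expander decomposition with length slack $\mathrm{poly}(1/\epsilon)$ and congestion slack $n^\epsilon$ can be computed in $m^{1+\epsilon}$ time.

This holds for every polynomially bounded length bound $h$. The algorithm of [HHT24] has an additional $\mathrm{poly}(h)$ factor in its running time.

**Theorem 1.2 (Emulators, informal).** A $\mathrm{poly}(1/\epsilon)$-step flow emulator with length slack $\mathrm{poly}(1/\epsilon)$ and congestion slack $n^\epsilon$ can be computed, with its embedding, in $m^{1+\epsilon}$ time.

**Theorem 1.3 (Flows, informal).** A flow oracle for an $O(\epsilon^{-4}\log(1/\epsilon))$-approximate concurrent or non-concurrent $k$-commodity flow with a cost budget can be computed in $(m+k)^{1+\epsilon}$ time.

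Our results are weaker than those of [HHL+24] in two respects. Our algorithms are sequential, and our flows do not come with a decomposition into few paths. The polynomials in Theorems 1.1 and 1.2 have large degree, and we do not claim that any exponent is optimal.

### 1.2 Our Techniques

**Step 1: Finding Expanders Without Recursive Embeddings.** We show that an $n^{-O(\epsilon^2)}$ fraction of the edges of any graph can be organized into very strong expanders, embedded along $\mathrm{poly}(1/\epsilon)$-step walks. If random walks stay trapped, they reveal a partition into smaller pieces, in the spirit of [ABS15]. If they spread, dependent random choice [Gow98] shows that sampled walks contain a hidden expander. We recover it by reweighting, as in semi-random recovery [JLM+23]. The recursion only deletes edges, so it never lengthens a path. The closest earlier tool is the router decomposition of [CP25].

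**Step 2: A Game in Which Lengths Add.** Each commodity keeps a random walk over previously found paths. We cluster the commodities by applying Step 1 to these walks, color the clusters randomly, and solve one single-commodity flow per color. If many commodities reach their own cluster, we route them by random walks in its expander. Otherwise many commodities reach many different clusters. Their walks then gain one step and become $n^\epsilon$ times more spread out, which can happen only $O(1/\epsilon)$ times.

This is a relative of the cut-matching games of [KRV09, HHG22, Chu23]. Its dichotomy resembles the clustering of [BS07].

**Step 3: Freezing and Repairing.** As in [HHT24], the decomposition proceeds in stages, with the uncertified weight shrinking geometrically. We freeze whatever a stage has certified and trim it, as in [SW19], when later cuts damage it. All stages can therefore use the same length thresholds.

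## 2 Overview

Section 3 fixes notation and introduces *mixers*, the expanders we use. Section 4 finds mixers in an arbitrary graph. Section 5 uses them in a cutmatch algorithm for many commodities, on which everything else depends. Section 6 derives the decomposition, and Section 7 derives emulators from it. Section 8 computes flows and does not depend on Sections 6 and 7.

## 3 Preliminaries

The graph $G=(V,E)$ is connected and undirected, with integral capacities $u\ge1$ and lengths $\ell\ge1$. The number $N=\mathrm{poly}(m+k)$ is at least $(m+k)^2$ and bounds all input numbers. We may replace it by a fixed power of itself.

The parameters $\epsilon,\delta$ lie between $(\log N)^{-c}$ and a small constant, for a small constant $c>0$. Hence $N^{\delta^4}$ exceeds every polylogarithmic factor, and $(\log N)^{O(1/\delta)}\le N^\delta$. Algorithms are randomized and succeed with high probability (w.h.p.). Arithmetic has unit cost.

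A *cut* is a function $y:E\to\mathbb Z_{\ge0}$ that is added to the lengths. We write
$$|y|=\sum_e u(e)y(e),\qquad \deg_y(v)=\sum_{e\ni v}u(e)y(e).$$
The *load* of a demand at $v$ is the total demand with an endpoint at $v$. The *edge representation* of a flow lists its value on both orientations of each edge.

We use four known tools.

- **Min-cost flow.** With polynomially bounded integral data, an optimal integral flow can be found in $m\exp((\log m)^{1-\Omega(1)})$ time [CKL+25]. Integral optimal duals follow from one shortest path computation in the residual graph [BNW22].
- **Path decomposition.** Dynamic trees [ST83] split an acyclic integral flow of value $p$ into unit paths in $\tilde O(m+p)$ time. Replaying the decomposition computes, in the same time, any weighted sum of the oriented paths, or all path lengths under new edge lengths.
- **Covers** [ABCP98]. In $mN^{O(\delta)}$ time one can compute clusters of diameter $O(h/\delta)$ such that any two vertices within distance $h$ share a cluster. Each vertex lies in at most $\omega=N^{O(\delta)}$ clusters.
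- **Regular expanders.** For every $n\le N$, a power of a constant-degree expander gives a regular $n$-vertex multigraph of degree $N^{O(\delta)}$ whose nontrivial normalized eigenvalues have absolute value at most $N^{-\delta}$.

### 3.1 Mixers

Let $\lambda=N^{-\delta}$ and let $J$ be the all-ones matrix. A symmetric nonnegative $n\times n$ matrix $W$ with $n\le N^2$ is *flat* if $\|W-J/n\|\le\lambda$ in spectral norm. A *mixer* is a nonempty principal submatrix of a flat matrix whose row sums are all at least $1/2$. We view it as a weighted multigraph.

**Lemma 3.1 (Mixing).** For every constant $C$ there is $t_0=O(1/\delta)$ such that the random walk $Q$ on any mixer, with stationary distribution $\pi$, has the following properties.

1. $|Q^{t_0}(x,x')-\pi(x')|\le N^{-C}\pi(x')$ for all $x,x'$.
2. If walks start with mass at most $\Lambda$ per vertex, each step puts at most $2\Lambda W(x,x')$ on the arc $(x,x')$.
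3. Any $x,x'$ are joined by a unit flow on $2t_0$-step walks that is at most twice the sum of the $t_0$-step walk flows from $x$ and from $x'$.

*Proof.* The degree-normalized matrix is a positive semidefinite rank-one matrix plus an error of norm at most $2\lambda$. So every eigenvalue other than the top one lies in $[-2\lambda,2\lambda]$. All row sums and stationary probabilities are between $N^{-O(1)}$ and $N^{O(1)}$, which gives item 1.

The starting mass is at most $2\Lambda$ times the vector of row sums, and the walk preserves this vector. This gives item 2.

For item 3, keep a portion of each walk flow that ends with distribution $\pi/2$. Double both portions and join them. ∎

**Lemma 3.2 (Trimming).** Let $W$ be flat, $10\lambda\le\mu\le1$ and $X_0\subseteq Z$. Suppose every row of $W[Z]$ outside $X_0$ has sum at least $d$. Delete $X_0$, then repeatedly delete any vertex whose remaining row sum is below $d-\mu$. At most $10|X_0|/\mu$ vertices are deleted.

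*Proof.* Let $z=|X_0|$. The claim is immediate if $z=0$ or $z>\mu n/10$. Otherwise suppose that $z$ further vertices are deleted, and call the first $z$ of them $Y$. Each has lost weight more than $\mu$, so
$$\mu z<\mathbf 1_Y^{\top}W\mathbf 1_{X_0\cup Y}\le 2z^2/n+\sqrt2\lambda z<\mu z,$$
a contradiction. ∎

## 4 Finding Mixers

This section shows that a fairly large fraction of any graph can be covered by mixers. The vertices of these mixers are *edges* of the graph. Set
$$\theta=N^{-6\delta^2},\qquad \Gamma=N^{\delta^2},\qquad T=\Theta(\delta^{-2}\log(1/\delta)),$$
with $T$ large enough that $\delta^2(1+\delta^2)^T\ge3$.

**Theorem 4.1.** Let $B$ be a bipartite multigraph with $M\le N^2$ edges. In $MN^{O(\delta)}$ time we can find vertex-disjoint subgraphs $B_c$, called *parts*, and for each part a mixer on a set $X_c\subseteq E(B_c)$, such that:

1. $\sum_c|X_c|\ge\theta M$.
2. Each mixer edge $\{e,e'\}$ is assigned a walk in $B_c$ with at most $2T+2$ edges that joins the left endpoints of $e$ and $e'$.
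3. Weighted by the mixer weights, these walks put load $N^{O(\delta)}$ on each edge of $B$.

For connected $B$, let $P$ be its random walk and let $\pi(v)=\deg(v)/2M$. The kernel $K_j(v,w)=P^j(v,w)/\pi(w)$ is symmetric and at most $2M$. Let $V_0,V_1,\dots$ be the stationary walk. Call $B$ *spreading* if
$$\Pr[K_T(V_0,V_T)\le\Gamma]\ge1/2.$$
The following procedures both take $MN^{O(\delta)}$ time, and both can check whether they have succeeded.

**Lemma 4.2.** If $B$ is spreading, then w.h.p. we find a mixer on at least $M/(8\Gamma)$ edges that satisfies items 2 and 3.

**Lemma 4.3.** If $B$ is not spreading, then w.h.p. we find $\sigma\le\Gamma^{-1/2}$ and a subgraph with at least $\sigma^{2\delta^2}M$ edges whose components each have at most $\sigma M$ edges.

*Proof of Theorem 4.1.* On each component, try Lemma 4.2. If it fails, apply Lemma 4.3 and recurse on the new components. The recursion depth is $O(\delta^{-2})$.

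By induction, a component with $M$ edges yields at least $M^{1-2\delta^2}/(8\Gamma)$ mixer vertices. Indeed, the sizes $M_c$ of the new components satisfy
$$\sum_cM_c^{1-2\delta^2}\ge(\sigma M)^{-2\delta^2}\sum_cM_c\ge M^{1-2\delta^2}.$$
Finally, $M^{1-2\delta^2}/(8\Gamma)\ge\theta M$. ∎

### 4.1 Proof of Lemma 4.2: Spreading Walks

**Choose a seed.** Let $Y_a=\{v:K_T(a,v)\ge1/4\}$. We have $K_T(V_0,V_T)<1/4$ with probability at most $1/4$. Hence $1/4\le K_T(V_0,V_T)\le\Gamma$ with probability at least $1/4$, and so
$$\mathbb E_{a\sim\pi}\,\pi(Y_a)\ge 1/(4\Gamma).$$
In particular, $\pi(Y_a)\ge1/(8\Gamma)$ with probability at least $1/(8\Gamma)$.

Put $\gamma=\lambda^2/(2^{20}\Gamma^3)$, and call $(v,w)$ *poor* if $K_{2T}(v,w)<\gamma$. Since
$$K_{2T}(v,w)=\sum_a\pi(a)K_T(a,v)K_T(a,w),$$
a poor pair lies inside $Y_a$ with probability at most $16\gamma$. By Markov's inequality, with probability at least $1/(16\Gamma)$ the seed $a$ satisfies both of the following:

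- $\pi(Y_a)\ge1/(8\Gamma)$;
- the poor pairs inside $Y_a$ have $\pi\times\pi$-measure at most $256\Gamma\gamma$.

The poor pairs then form at most a $\lambda^2/64$ fraction of $Y_a\times Y_a$. We try $O(\Gamma\log N)$ seeds, compute each $Y_a$ exactly, and discard seeds that fail the first condition.

The set $Y_a$ lies on one side of $B$. Let $X$ be the set of edges incident to it. Then $n:=|X|\ge M/(4\Gamma)$. For $e\in X$, let $v(e)$ be its endpoint in $Y_a$.

**Sample candidates.** For each $e\in X$, run $\nu=\Theta(\Gamma\log N/(\gamma\lambda^2))$ independent walks of length $2T$ from $v(e)$. When one ends in $Y_a$, choose a uniform edge $e'$ at its endpoint and record the *candidate* $(e,e')$. A single walk records $e'$ with probability $K_{2T}(v(e),v(e'))/2M$.

The starting measure is at most $\nu$ times the degree vector. So w.h.p. every element of $X$ is in at most $3\nu$ candidates, and every edge of $B$ is traversed $O(T\nu)$ times.

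Let $w_{\max}=8\Gamma/(\gamma\nu)$. For candidate weights $w$ in $[0,w_{\max}]$, let $W(w)$ be the symmetrized weight matrix. The total candidate weight at any element of $X$ is at most $\rho=24\Gamma/\gamma=N^{O(\delta)}$. Every such weighting satisfies items 2 and 3, after adding $e$ and $e'$ to the walk if $Y_a$ is on the right side.

**A good weighting exists.** Give poor candidates weight zero. Give every other candidate the weight
$$\frac{2M}{n\nu K_{2T}(v(e),v(e'))}\le w_{\max}.$$
The expected weight matrix has entry $1/n$ on non-poor pairs and zero elsewhere. It is within $\lambda/8$ of $J/n$ in Frobenius norm.

Each walk contributes an independent matrix of norm at most $w_{\max}$. Expected row and column sums are at most $1$, so both matrix variances are at most $w_{\max}$. The matrix Bernstein inequality [Tro12] bounds the deviation from the mean, w.h.p., by
$$O\big(\sqrt{w_{\max}\log N}+w_{\max}\log N\big)\le\lambda/8.$$
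So some weighting has $\|W(w)-J/n\|\le\lambda/4$.

**Find one.** Let $Z(w)$ be block diagonal with blocks $\pm(W(w)-J/n)$. We use matrix multiplicative weights [AK16]. For matrices $Z_1,\dots,Z_I$ of norm $O(\rho)$ and a suitable step size $\eta$, the trace-one matrices $Y_i\propto\exp(\eta\sum_{j<i}Z_j)$ satisfy
$$\lambda_{\max}\Big(\frac1I\sum_iZ_i\Big)\le\frac1I\sum_i\langle Y_i,Z_i\rangle+O\Big(\rho\sqrt{\log N/I}\Big).$$
Take $I=\Theta(\rho^2\lambda^{-2}\log N)$. Let $Z_i=Z(w_i)$, where $w_i$ minimizes $\langle Y_i,Z(w)\rangle$ over the box up to error $\lambda/8$. The average weighting then has $\|W-J/n\|\le\lambda/2$.

The objective is affine in $w$, and each coefficient is a difference of two entries of $Y_i$. A Johnson–Lindenstrauss sketch of $Y_i^{1/2}$ with $O(\zeta^{-2}\log N)$ columns estimates each entry $Y_i(x,x')$ within $\zeta(Y_i(x,x)+Y_i(x',x'))$. The resulting error in the objective is $O(\zeta\rho)$, so $\zeta=\Theta(\lambda/\rho)$ suffices. Each column takes $N^{O(\delta)}$ Taylor terms, and each term is a multiplication by a sparse matrix plus a low-rank one. The power method then certifies that $W$ is flat.

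**Trim.** At most $16\lambda^2n$ rows of $W$ have sum below $3/4$. Lemma 3.2 with $d=3/4$ and $\mu=1/4$ leaves a mixer on at least $n/2$ vertices. ∎

### 4.2 Proof of Lemma 4.3: Trapped Walks

**Choose a scale.** Let $\xi_j=K_j(V_0,V_j)$. Then
$$\mathbb E[\xi_{j+1}/\xi_j]\le\sum_{a,v,w}\pi(a)\pi(v)P(v,w)K_{j+1}(a,w)=1.$$
So with probability at least $1/4$, we have $\xi_T>\Gamma$ and $\xi_{j+1}\le4T\xi_j$ for all $j<T$.

On this event, $\xi_0\le N^3$ and the choice of $T$ imply that some $j<T$ has $\xi_j\le\xi_{j+1}^{1+\delta^2}$. For the last such $j$ we also have $\xi_{j+1}\ge\xi_T>\Gamma$. By pigeonhole there are a fixed $j$ and a power of two $L\in[\Gamma/2,2M]$ such that, with probability $\Omega(1/(T\log N))$,
$$L\le\xi_{j+1}<2L\qquad\text{and}\qquad L/(4T)\le\xi_j\le4L^{1+\delta^2}.$$

Say that $a$ *covers* an arc $(v,w)$ if $K_j(a,v)$ and $K_{j+1}(a,w)$ are both at least $L/(4T)$. The law of $(V_0,V_j,V_{j+1})$ has density $K_j(a,v)$ with respect to an independent pair consisting of $a\sim\pi$ and a uniform arc. Hence such an $a$ covers such an arc with probability
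$$\Omega\big(L^{-1-\delta^2}/(T\log N)\big).$$

**Grow balls.** Draw $\lfloor L/(64T)\rfloor$ independent seeds from $\pi$. From each seed $a$, run $\Theta(TM\log N/L)$ walks to obtain empirical estimates $\hat K_j(a,\cdot)$ and $\hat K_{j+1}(a,\cdot)$. The *ball* of $a$ is the set of vertices where the two estimates sum to at least $L/(8T)$.

Put $\sigma=16T/L\le\Gamma^{-1/2}$. Three facts hold.

- Every ball has $\pi$-measure at most $\sigma$, since each estimate has $\pi$-average $1$.
- A fixed vertex lies in the ball of a random seed with probability at most $\sigma$, by Markov's inequality.
- If $a$ covers an arc, then w.h.p. its ball contains both endpoints, by a Chernoff bound.

Keep an edge if some ball contains both its endpoints and no other ball contains either. Each resulting component lies in one ball, so it has at most $\sigma M$ edges.

The other seeds interfere with a given edge with probability at most $1/2$. So the expected fraction of edges kept is
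$$\Omega\big(L^{-\delta^2}/(T^2\log N)\big)\ge2\sigma^{2\delta^2},$$
where we used $L^{\delta^2}\ge N^{\delta^4}/2$. A trial takes $\tilde O(M)$ time and succeeds with probability $N^{-O(\delta^2)}$. Repeat it $N^{O(\delta^2)}$ times for every choice of $j$ and $L$. ∎

## 5 Cutmatch for Many Commodities

This section proves the subroutine behind all of our results. It is a counterpart of the weak cutmatch of [HHL+24], with polynomial slack and no dependence on $h$.

**Theorem 5.1 (Cutmatch).** We are given $p\le N$ vertex pairs, a common weight $\tau>0$, an integer $h\le N^{O(1)}$, and $\phi\le1$. In $(m+p)N^{O(\delta)}$ time we can compute a cut $y$, a set of implicitly stored paths of length at most $h$ called *links*, and a partition of the pairs into *separated*, *served* and *leftover*. For $\kappa=N^{O(\delta)}$ and $t=O(\delta^{-4}\log(1/\delta))$, the following hold.

1. There are at most $m$ leftover pairs, and none if $\tau\le1$.
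2. Separated pairs have distance greater than $h/2$ under $\ell+y$, and $|y|\le\phi h\tau\cdot\#\{\text{separated pairs}\}$.
3. There are $(m+p)N^{O(\delta)}$ links. Sending $\tau$ along each causes congestion at most $\kappa/\phi$.
4. Each served pair $i$ has a nonnegative vector $f_i$ on oriented links, of total weight at most $t$. We have $\sum_if_i\le\kappa$ on every link. The vector $f_i$ sends one unit between the endpoints of $i$, up to conservation errors totalling $N^{-C}$, for any prescribed constant $C$. Moreover, $2f_i$ dominates an exact unit flow on walks of at most $t$ links.
5. Within the same time bound, we can compute the edge representation in $G$ of any nonnegative combination of the $f_i$, or the total lengths of all $f_i$ under given edge lengths.

### 5.1 Matching Rounds

Give each pair $i$ two private *terminals* $a_i,b_i$, located at its endpoints. Let $\phi'=\phi/N^{O(\delta)}$, to be fixed below. Put $c_e=\lfloor u(e)/(\phi'\tau)\rfloor$, and let $m_0$ be the number of edges with $c_e=0$.

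A *round* receives a set $U$ of pairs and a coloring of $U$. For each color, it finds an integral flow from the $a$-terminals to the $b$-terminals of that color that maximizes
$$\sum_P(h-\ell(P))f(P).$$
Terminals have capacity $1$, and both orientations of $e$ have capacity $c_e$. This is a min-cost flow problem. Every flow path has length at most $h$, since otherwise deleting it would improve the objective. These paths are the links of the round. They form a matching that respects the colors.

**Lemma 5.2.** If a round returns fewer than $|U|/4$ links, we obtain a cut of size at most $\phi'\tau h(|U|+m_0)$ that puts half of the pairs in $U$ at distance greater than $h/2$.

*Proof.* The dual for one color has nonnegative terminal variables $z_i,z_i'$ and arc variables $y$. It satisfies $z_i+(\ell+y)(P)+z'_{i'}\ge h$ for every $a_i$–$b_{i'}$ path $P$ of positive capacity. The dual objectives of all colors sum to less than $h|U|/4$. So at least half of the pairs have $z_i+z_i'<h/2$.

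Sum the arc variables over colors and orientations, and put $y(e)=h$ whenever $c_e=0$. This cut separates those pairs. The size bound follows because $u(e)\le2c_e\phi'\tau$ when $c_e\ge1$, and $u(e)<\phi'\tau$ otherwise. ∎

### 5.2 The Game

**Lemma 5.3.** Let $I$ be a nonempty set of pairs. Using $N^{O(\delta)}$ rounds, each with $N^{O(\delta)}$ colors, we can do one of the following for some $U\subseteq I$ with $|U|\ge N^{-O(\delta)}|I|$: apply Lemma 5.2 to $U$, or serve $U$ as in items 4 and 5.

The game has levels $j=0,1,\dots$. The *front* terminal of $i$ is $a_i$ on even levels and $b_i$ on odd levels. Its other terminal is the *back* terminal.

Level $j$ has a set $U_j\subseteq I$. Each $i\in U_j$ has a distribution $P_j(i)$ on $j$-link walks starting at its front terminal. Initially $U_0=I$ and the walks are empty. Put $q=\lceil N^{2\delta}\rceil$, and let $\Delta=N^{O(\delta)}$ be sufficiently large.

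**Algorithm 1: one level of the game.**

1. Sample $\Delta$ walks from each $P_j(i)$. Form a bipartite multigraph $B$ with one edge per walk, from $i$ on the left to the walk's last terminal on the right. Apply Theorem 4.1 to $B$.
2. If $i$ lies in a part, call that part $c(i)$. Let $\rho_i$ be the probability that a walk from $P_j(i)$ ends on the right side of $c(i)$. Estimate $\rho_i$ with fresh samples. Let $U'$ consist of those $i$ that have an incident edge $e_i\in X_{c(i)}$ and whose estimate is at least $\theta/16$.
3. Run $q$ rounds on $U'$. In each round, color the parts independently and uniformly with $q$ colors, and give $i$ the color of $c(i)$. If a round returns fewer than $|U'|/4$ links, stop and apply Lemma 5.2.
4. Call a link from the back of $i$ to the front of $i'$ *closing* if $c(i)=c(i')$. If some round has at least $|U'|/8$ closing links, stop and serve the pairs at their back terminals.
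5. Let $U_{j+1}$ consist of the pairs with at least $q/16$ non-closing links at their back terminal. To sample from $P_{j+1}(i)$, follow a uniformly random one of these links, say to $i'$. Continue with a walk from $P_j(i')$ conditioned on ending in $c(i')$.

*Proof of Lemma 5.3.* We maintain three invariants.

- (a) $|U_j|\ge(\theta/32)^j|I|$.
- (b) Under each $P_j(i)$, every terminal is the endpoint with probability at most $N^{-\delta j}$.
- (c) One walk from each $P_j(i)$ uses any given link at most $(512/\theta)^j$ times in expectation.

Invariant (b) is impossible for $j\ge2/\delta$, since there are at most $2N$ terminals. So the game stops within $O(1/\delta)$ levels. All powers of $\theta$ that arise are therefore $N^{\pm O(\delta)}$. In particular, rejection sampling draws from $P_j(i)$ in $N^{O(\delta)}$ time.

**Many pairs enter $U'$.** The parts depend on the sample, so we take a union bound over all $\exp(O(|I|\log N))$ assignments of vertices to parts.

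Fix one assignment. Count the sampled edges that lie inside a part and whose left endpoint has $\rho_i\le\theta/8$. The mean is at most $\theta\Delta|U_j|/8$. The count exceeds twice this bound with probability at most $\exp(-\theta\Delta|U_j|/24)$, which suffices for large enough $\Delta=N^{O(\delta)}$.

The mixers contain at least $\theta\Delta|U_j|$ edges. So at least $\theta|U_j|/2$ pairs have an edge in a mixer and $\rho_i>\theta/8$. W.h.p. all of these enter $U'$, and every member of $U'$ has $\rho_i\ge\theta/32$.

**The invariants persist.** If we reach step 5, there are at least $q|U'|/8$ non-closing links. Each terminal has at most $q$ links, so $|U_{j+1}|\ge|U'|/16$. This gives (a).

W.h.p. any two distinct parts share a color in only $O(\log N)$ rounds. So the first link of $P_{j+1}(i)$ enters a given part with probability $O(\log N/q)$. The walk then ends in that part, and parts are disjoint. The largest endpoint probability is therefore multiplied by at most
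$$O(\log N/q)\cdot32/\theta\le N^{-\delta}.$$
This gives (b).

Each $i'$ has at most $q$ links, each followed with probability at most $16/q$. Conditioning costs a factor of at most $32/\theta$. This gives (c).

**Serving.** Suppose we stop in step 4, and let the closing link of $i$ lead to $i'$. Then $e_i$ and $e_{i'}$ are vertices of the same mixer. Define $f_i$ as the sum of three terms:

- the $t_0$-step mixer walk flow from $e_i$;
- the reversal of the $t_0$-step mixer walk flow from $e_{i'}$;
- the closing link.

Expand mixer edges into walks in $B$, and edges of $B$ into links. Reverse $f_i$ if necessary to match the orientation of the pair. Its total weight is at most
$$1+2t_0(2T+2)\cdot O(1/\delta)=O(\delta^{-4}\log(1/\delta)).$$

Each mixer vertex starts at most two walks. Lemma 3.1, item 3 of Theorem 4.1, and invariant (c) with a Chernoff bound show that $\sum_if_i\le N^{O(\delta)}$ on each link. The conservation error and the dominated exact flow come from Lemma 3.1.

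A combination of the $f_i$ is evaluated by $O(t_0)$ multiplications with the mixer matrices, followed by expanding walks and replaying path decompositions. Applying the transposed operations computes the lengths of all $f_i$. ∎

*Proof of Theorem 5.1.* Play the game on the unresolved pairs while more than $m_0$ remain. Each game resolves an $N^{-O(\delta)}$ fraction of them, so there are $N^{O(\delta)}$ games. Item 1 holds because $m_0\le m$, and $m_0=0$ when $\tau\le1$.

Let $y$ be the sum of the cuts found. A game that produces a cut has $m_0<|I|\le N^{O(\delta)}|U|$. Its cut therefore has size at most $\phi'\tau hN^{O(\delta)}$ per separated pair, and we choose $\phi'$ so that item 2 holds.

We solve $N^{O(\delta)}$ single-commodity flows, each of congestion at most $2/\phi'$, which gives item 3. Items 4 and 5 follow from Lemma 5.3. ∎

## 6 Length-Constrained Expander Decomposition

This section proves the formal version of Theorem 1.1.

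**Theorem 6.1.** We are given an integral node-weighting $A$ and positive integers $h$ and $1/\phi$. In $mN^{O(\epsilon)}$ time we can compute a cut $y$ with $|y|\le\phi h|A|$ and a capacitated graph $H$ on $V$ with $mN^{O(\epsilon)}$ edges. For some $s=\mathrm{poly}(1/\epsilon)$, the following hold.

1. The edges of $H$ are embedded along links of $\ell$-length at most $sh$, with congestion $N^{O(\epsilon)}/\phi$.
2. Consider any demand with load at most $A_y:=A+\deg_y/(\phi h)$ whose pairs are within distance $h$ under $\ell+y$. It can be routed in $G$ with $(\ell+y)$-length at most $sh$ and congestion $N^{O(\epsilon)}/\phi$. It can also be routed in $H$ with at most $s$ steps and congestion $N^{O(\epsilon)}$.

Capping $y$ at $2sh$ preserves these statements. By the flow characterization of length-constrained expanders [HRG22], $y/(2sh)$ is then a linked $(h,2s)$-length expander decomposition with congestion slack $N^{O(\epsilon)}$, in the terminology of [HHL+24].

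### 6.1 Construction

Multiply $A$ and $u$ by $h$, so that $A_y$ is always integral. Set $\delta=\epsilon^2$. Let $R=O(1/\epsilon)$ be a bound on the number of stages, justified below. Let $h_1=O(h/\delta)$ be the integral diameter bound for covers of radius $h$. Define
$$r=2\lceil1/\delta\rceil+2,\qquad h_2=4rh_1,\qquad D=16t_0th_2,\qquad h_3=2(D+h).$$
Stage $p$ uses $\phi_p=\phi N^{-c_0\delta(p+1)}$, for a large constant $c_0$.

Weight is carried by *tokens* located at vertices. Tokens certified in an earlier stage are *active*, and uncertified weight lies in the *pool*. At every vertex, the active and pool weights sum to at least $A_y(v)$. Initially $y=0$ and the pool is $A$. To *deactivate* an active token is to return its weight to the pool.

Each finished stage leaves a cover. Each cluster $S$ of that cover has a *core* $Z_S$, which is a mixer on tokens of the stage, or is empty. A deactivated token may remain in a core.

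A pair served in a finished stage *breaks* when the total length of its vector $f_i$ grows by more than $h$ within one later stage. An unbroken pair served with length bound $h'\ge h$ thus has total length at most $th'+Rh\le2th'$. By item 4 of Theorem 5.1 and Markov's inequality, $4f_i$ dominates a unit flow on paths of length at most $8th'$.

All mixer edges within a core will be served, unbroken pairs with $h'=h_2$. By Lemma 3.1, every core therefore has diameter at most $D$ under the current lengths.

**Algorithm 2: stage $p$.** Let $w_p$ be the pool weight, and terminate if $w_p=0$. Represent the pool by tokens of weight
$$\tau_p=\max\{1,\lfloor w_p/(mN^{2\epsilon})\rfloor\}.$$
As the pool grows, add tokens so that each vertex has its cumulative pool weight rounded up to a multiple of $\tau_p$. Repeat the following steps.

1. **Dissolve.** While some core $Z_S$ has weight at most $1/(4\omega R)$ times the pool weight in $S$, deactivate its tokens and discard it.
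2. **Create pairs.** Compute a cover of radius $h$ under $\ell+y$. Put a regular expander on the pool tokens of each cluster, and call its edges *router pairs*. For each pool token $x$ and each earlier cluster $S\ni x$ that still has a core, create an *attachment pair* from $x$ to a token of $Z_S$, unless $(x,S)$ is marked *far*. Spread these partners evenly over $Z_S$.
3. **Cutmatch.** Apply Theorem 5.1 with lengths $\ell+y$, weight $\tau_p$ and parameter $\phi_p$. Use length bound $h_2$ for the router pairs, and length bound $h_3$ in a second call for the attachment pairs.
4. **Freeze.** If the separated pairs weigh at most $w_pN^{-2\epsilon}$, discard both cuts and keep the cover and the links. From each cluster's expander, delete the endpoints of unserved router pairs. Trim to normalized row sums at least $1-(p+1)/(2R)$ to obtain its core. A pool token becomes active if it remains in all its cores and all its attachments are served. The other pool tokens form the next pool, and the stage ends.
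5. **Repair.** Otherwise add both cuts to $y$, and add the growth of $A_y$ to the pool. Delete the endpoints of broken router pairs from their cores, and trim all cores to row sums at least $1-(p+1)/(2R)$. Deactivate every token that left a core, whose attachment broke, or whose attachment partner left its core. If an attachment of $x$ to $Z_S$ was just separated and its partner remains in $Z_S$, mark $(x,S)$ far.

Two observations will be useful. First, a far token is at distance greater than $h_3/2-D=h$ from its whole core. This remains true, since cores shrink and distances grow.

Second, step 1 and the even spreading ensure that each core token receives attachments totalling at most $5\omega R$ times its own weight in any one iteration. Here we use that $\tau_p$ is nonincreasing in $p$.

### 6.2 Analysis

**Lemma 6.2.** Throughout stage $p$, the pool weighs at most $4w_p$. The pairs separated in its non-final iterations have total weight $X\le N^{O(\delta)}w_p$, where the hidden constant does not depend on $c_0$.

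*Proof.* We argue by induction over iterations, so the pool bound may be assumed for the calls made so far. Let $P$ be the current pool weight. Let $Z$ be the sum of the growth of $A_y$, the weight removed from cores in step 5, and the weight deactivated in step 5, all during this stage.

**Damage is small.** The cuts of this stage have total size at most $\phi_ph_3X$. By Theorem 5.1, the pairs frozen in stage $p'<p$ have combined congestion $O(\kappa^2/\phi_{p'})$. The weight of those that break is therefore
$$O(\kappa^2/\phi_{p'})\cdot\phi_ph_3X/h.$$
Apply Lemma 3.2 with $\mu=1/(2R)$ to all deletions of this stage. Each broken router pair accounts for at most $40R$ deleted core tokens. Each deleted core token deactivates $O(\omega R^2)$ times its weight. The growth of $A_y$ is at most $2\phi_ph_3X/(\phi h)$. Hence
$$Z\le N^{(c_1-c_0)\delta}X\tag{1}$$
for an absolute constant $c_1$.

**The pool is bounded by the damage.** Rounding adds at most $w_p$ to the pool. Each vertex lies in at most $\omega R$ earlier clusters, so step 1 adds at most $P/4$ in total. Hence
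$$P\le3w_p+2Z.\tag{2}$$

**Few router pairs are separated.** We use a ball-growing potential, related to the one in [HRG22]. Fix the set of pool tokens present in the latest calls. Let $B_j(x)$ be the set of those within distance $jh_1$ of $x$, and define
$$\Phi(x)=\sum_{j=1}^r\ln|B_j(x)|\in[0,r\ln N].$$
This quantity never increases as $y$ grows.

Suppose the router pair $(x,x')$ is separated. Before the cut, its distance is at most $h_1$, and some $j\le r-2$ has $|B_{j+2}(x)|\le N^\delta|B_j(x)|$. Both $B_{j+1}(x)$ and $B_{j+1}(x')$ contain $B_j(x)$ and lie inside $B_{j+2}(x)$.

After the cut, the distance exceeds $2rh_1$, so these two balls are disjoint. One of them has lost half of the old $B_j(x)$. Thus $\Phi(x)$ or $\Phi(x')$ drops by at least $N^{-\delta}/2$. Each token is in $N^{O(\delta)}$ router pairs per iteration. So the separated router pairs weigh $N^{O(\delta)}P$ in total.

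**Few attachments are separated.** A separated attachment either becomes far or loses its partner. The first case accounts for weight at most $\omega RP$, and the second for at most $5\omega RZ$. Altogether,
$$X\le N^{c_2\delta}(P+Z)\tag{3}$$
for an absolute constant $c_2$.

Take $c_0=c_1+c_2+1$. Inequalities (1)–(3) give $X\le4N^{c_2\delta}w_p$ and $P\le4w_p$. ∎

*Proof of Theorem 6.1.*

**Time and cut size.** By Lemma 6.2, a stage has $N^{O(\epsilon)}$ iterations, each with $mN^{O(\epsilon)}$ pairs. At freezing, the separated and leftover pairs weigh at most $3w_pN^{-2\epsilon}$. Lemma 3.2 gives
$$w_{p+1}\le O(R)\,w_pN^{-2\epsilon}\le w_pN^{-\epsilon}.$$
Weights are integral, so the pool is empty after $R=O(1/\epsilon)$ stages. The total cut size is at most
$$\sum_p\phi_ph_3\cdot4N^{c_2\delta}w_p\le\phi h|A|.$$

**The graph $H$.** Let $H$ contain the links frozen in each stage $p$, with capacity $\tau_p$. Since $R\delta=O(\epsilon)$, every $\phi_p$ is at least $\phi N^{-O(\epsilon)}$. This gives item 1.

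**Routing.** Distribute the given demand over the active tokens, so that no token receives more than its weight. Consider demand between tokens $x,x'$ from stages $p\le p'$. Their final distance is at most $h$, so they share a cluster $S$ in the cover of stage $p$. Since $x$ is active, its core $Z_S$ still exists and contains $x$.

If $p'=p$, then $x'\in Z_S$ too. Otherwise $(x',S)$ was not far at the end of stage $p'$, because $x\in Z_S$ is within distance $h$ of $x'$. So $x'$ had an attachment to $Z_S$. Since $x'$ is active, that attachment is served and unbroken, and its partner remains in $Z_S$.

Route along the attachment if there is one, and then through the core using Lemma 3.1. Each core token has load $N^{O(\delta)}$ times its weight, so each served pair also carries $N^{O(\delta)}$ times its weight. Both congestion bounds now follow from Theorem 5.1.

The paths have length at most $8th_3+D$ and use at most $t+2t_0t$ links. These bounds are $\mathrm{poly}(1/\epsilon)\cdot h$ and $\mathrm{poly}(1/\epsilon)$, respectively. ∎

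## 7 Low-Step Emulators

Following [HHL+24], a graph $G'$ is a *$t'$-step emulator* of $G$ with length slack $s'$ and congestion slack $\kappa'$ if two conditions hold.

- $G'$ embeds into $G$ with congestion $1$, each edge along paths no longer than itself.
- Every flow in $G$ can be rerouted in $G'$ with at most $\kappa'$ times its congestion. Each path is replaced by paths with at most $t'$ edges and at most $s'$ times its length.

**Theorem 7.1.** In $mN^{O(\epsilon)}$ time we can compute a $\mathrm{poly}(1/\epsilon)$-step emulator with $mN^{O(\epsilon)}$ edges, length slack $\mathrm{poly}(1/\epsilon)$ and congestion slack $N^{O(\epsilon)}$. Within the same time, the edge representation of a flow in the emulator can be mapped back to $G$.

*Proof.* We use the hierarchy of [HHL+24]. Theorem 6.1 handles every length scale directly, so no stacking is needed.

Fix a power of two $h$, and scale the capacities by $h$. Let $A_0$ be the capacitated degree. Given $A_i$, apply Theorem 6.1 with length bound $3h$ and $1/\phi=\lceil N^\epsilon\rceil$ to obtain $y_i$ and $H_i$. Put $A_{i+1}=\deg_{y_i}/h$. These weightings are integral and satisfy $|A_{i+1}|\le6\phi|A_i|$, so they vanish after $O(1/\epsilon)$ levels.

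Consider a flow of congestion $1$ on paths of length at most $h$. At level $i$ we hold subpaths of its paths, with endpoint load at most $A_i$. If a subpath has $y_i$-length less than $2h$, route its demand directly in $H_i$.

Otherwise choose $\xi\in[0,h)$ uniformly. Remove the longest prefix and the longest suffix of $y_i$-length at most $\xi$. They are disjoint, and each has $(\ell+y_i)$-length at most $2h$. Route their demands in $H_i$, and pass the middle to level $i+1$.

An edge $e$ becomes the first edge of the middle with probability at most $y_i(e)/h$, and likewise the last edge. Averaging over $\xi$, the new endpoint load is at most $A_{i+1}$. The demand given to $H_i$ therefore has load at most $A_i+A_{i+1}\le(A_i)_{y_i}$, so Theorem 6.1 applies. Each original path uses $O(s/\epsilon)$ edges in total.

Take the union of all $H_i$ over all $O(\log N)$ relevant values of $h$. Give edges at scale $h$ length $3sh$, undo the scaling, and divide capacities by the total embedding congestion $N^{O(\epsilon)}$. Route a path of length in $(h/2,h]$ at scale $h$. Its length grows by a factor $O(s^2/\epsilon)$. Mapping a flow back amounts to computing a weighted sum of links. ∎

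## 8 Multi-Commodity Flow

Edges now have integral costs $b\ge0$, and there is an integral budget $\beta\ge1$. A flow is *feasible* if it respects the capacities and costs at most $\beta$. The *concurrent* problem asks to route $\alpha D$ for a given integral demand $D$ and maximum $\alpha$. The *non-concurrent* problem asks for maximum total value $\alpha$ between the given pairs.

A commodity's flow $F_i$ may contain cycles, which count towards its load and cost. A *flow oracle* returns the edge representation of $\sum_{i\in S}F_i$ for any set $S$ of commodities.

**Theorem 8.1.** For both problems, we can compute a flow oracle for a feasible $O(\epsilon^{-4}\log(1/\epsilon))$-approximate flow in $(m+k)N^{O(\epsilon)}$ time. Each query takes the same time.

We use Theorem 5.1 with $\delta=\epsilon$. A *near-flow* may have conservation errors totalling $N^{-C'}$ per commodity, for a large constant $C'$.

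### 8.1 Oracle for Flow Boosting

**Lemma 8.2.** We are given polynomially bounded integral lengths and numbers $\alpha,\Lambda\in[N^{-O(1)},N^{O(1)}]$. Suppose a capacity-respecting flow $F^*$ of total length at most $\Lambda$ achieves objective $\alpha$. Then in $(m+k)N^{O(\epsilon)}$ time we find an oracle for a near-flow with objective at least $\alpha/4$, total length $O(t\Lambda)$ and congestion $N^{O(\epsilon)}$.

*Proof.* Let $p=64(m+k)$.

**Concurrent case.** Start with $D_1=\alpha D$ and process $h=1,2,4,\dots$. Split the remaining demand $D_h$ into pairs of weight $\tau=|D_h|/p$, rounding each commodity down. Apply Theorem 5.1 with $\phi=1/32$ and route the served pairs. Everything else forms $D_{2h}$.

Rounding and leftover pairs account for at most $|D_h|/64$. Let $L(x)$ be the value of $F^*$ on paths longer than $x$. Every path of a separated commodity has $\ell$-length or $y$-length greater than $h/4$. Its $y$-length is that large for at most $4|y|/h\le|D_h|/8$ units of $F^*$. Hence
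$$|D_{2h}|\le L(h/4)+|D_h|/4.$$
We have $\sum_hhL(h/4)\le8\Lambda$ and $|D_1|\le\Lambda$. Summing the recurrence gives $\sum_hh|D_h|\le34\Lambda$, so the total length routed is $O(t\Lambda)$.

Once $h/4$ exceeds every simple path length, the remaining demand decays geometrically. After $O(\log N)$ calls it can be treated as conservation error.

**Non-concurrent case.** At least half of $F^*$ uses paths of length at most $h_0=2\Lambda/\alpha\ge2$. Put $h=\lceil4h_0\rceil$ and $\phi=1/(10(1+\log_2k))$. Initially all commodities are active.

Give the active commodities equal numbers of pairs, between $p/2$ and $p$ in total, with total weight $\alpha$. Apply Theorem 5.1. If a quarter of the pairs are served, output their flow, whose length is at most $\alpha th=O(t\Lambda)$. Otherwise at least half of the active commodities are separated. Deactivate them and repeat.

If all commodities were deactivated, the sum of the cuts would have size at most $\phi h\alpha(1+\log_2k)\le\alpha h_0/2$. It would also add more than $h_0$ to every path in the short half of $F^*$. Since $F^*$ respects the capacities, this is impossible. ∎

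### 8.2 Proof of Theorem 8.1

Guess a power of two $\alpha$ that is at most the optimum and more than half of it. We remove the congestion by multiplicative weights, following [GK07, HHL+24].

Let $U=\sum_eu(e)$, and let $\kappa'$ be the congestion bound in Lemma 8.2. Maintain edge weights $w_e$, initially $1$, and put $p_e=w_e/\sum_{e'}w_{e'}$. In each iteration use the lengths
$$\ell(e)=1+\left\lfloor U\left(\frac{p_e}{u(e)}+\frac{b(e)}{\beta}\right)\right\rfloor.$$
Every feasible flow has total length at most $3U$. Lemma 8.2 therefore returns $F$ with cost $O(t)\beta$ and $\sum_ep_eF(e)/u(e)=O(t)$.

Multiply $w_e$ by $\exp(F(e)/(\kappa'u(e)))$. The total weight grows by a factor $1+O(t/\kappa')$. After $\lceil\kappa'\ln m\rceil$ iterations, the average near-flow has congestion $O(t)$ and cost $O(t)\beta$.

It remains to repair conservation. Fix a spanning tree, and let $g_i$ be the signed tree flow that cancels the error of commodity $i$. Then $|g_i(e)|\le\eta:=N^{-C'}$. Add $(\eta+g_i(e))/2$ and $(\eta-g_i(e))/2$ to the two orientations of each tree edge. The result is an exact flow, and the added load and cost are negligible.

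For a query $S$, the vector $\sum_{i\in S}g_i$ is determined in linear time by the conservation error of the summed near-flow. So the repaired flow also has an oracle.

Finally, scale the flow down by $O(t)$ to make it feasible. We try all $O(\log N)$ guesses for $\alpha$, discard failed runs, scale each result by its computed congestion and cost, and return the best. ∎

Theorems 1.1–1.3 follow from Theorems 6.1, 7.1 and 8.1 by dividing $\epsilon$ by a constant.
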